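\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}\newcommand{\Eb}{\mathbb E}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Oc}{\mathcal O}\newcommand{\Cc}{\mathcal C}\newcommand{\Dc}{\mathcal D}
\newcommand{\Ec}{\mathcal E}\newcommand{\Fc}{\mathcal F}\newcommand{\Gc}{\mathcal G}
\newcommand{\Hc}{\mathcal H}\newcommand{\Lc}{\mathcal L}\newcommand{\Nc}{\mathcal N}
\newcommand{\Pc}{\mathcal P}\newcommand{\Rc}{\mathcal R}\newcommand{\Yc}{\mathcal Y}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\mf}{\mathfrak m}\newcommand{\af}{\mathfrak a}\newcommand{\tf}{\mathfrak t}
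\newcommand{\Db}{\mathbf D}\newcommand{\Gb}{\mathbf G}
\newcommand{\rhobar}{\overline\rho}\newcommand{\rbar}{\overline r}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\rec}{rec}\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\cInd}{c-Ind}
\newcommand{\op}{\mathrm{op}}\newcommand{\reg}{\mathrm{reg}}\newcommand{\std}{\mathrm{std}}

\title{Mod $\ell$ multiplicities in unitary Shimura sets without banality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the patched module of a definite unitary group attached to a central simple algebra $B$ of any degree and with any Hasse invariants. There is no congruence condition on the primes at which $B$ ramifies, and types of arbitrary depth are allowed there. The patched module is a product of explicit local modules, so mod $\ell$ multiplicities are products of local factors. We assume that the residual representation has large image, and that at each ramified prime either its inertial image has order prime to $\ell$ or its deformation ring is smooth.

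When $B\not\cong B^{\op}$ the patched module need not be self-dual. In place of self-duality we compare the basic loci of one Shimura variety at two complex conjugate primes, using the spectral action of Fargues and Scholze.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Patching, introduced by Taylor and Wiles \cite{TW} and recast by Kisin \cite{Kisin}, turns a space of $\ell$-adic automorphic forms into a maximal Cohen--Macaulay module $M_\infty$ over a ring $R_\infty$ built from local Galois deformation rings. The original space is an explicit quotient of $M_\infty$. Thus $M_\infty$ determines it as a Hecke module, and in particular determines the multiplicity of a mod $\ell$ eigensystem. The conjectures of Zhu \cite{ZhuCoh} and of Emerton, Gee and Hellmann \cite{EGH} predict that $M_\infty$ is a product of locally defined modules.

If $R_\infty$ is regular then $M_\infty$ is free \cite{Diamond}. At a prime where the group comes from a nonsplit central simple algebra $B$, the ring can be singular and the module need not be free. Manning found a way to identify it in this situation: if $M_\infty$ is self-dual of rank one, it is a square root of the dualizing module in the class group of $R_\infty$. He carried this out, modulo $\ell$, for quaternion algebras \cite{Man21}, and for unitary groups attached to $B=M_2(D)$ with $D$ a quaternion algebra ramified only at banal primes \cite{Man24}. Funck and Shotton \cite{FuSh} computed the relevant local class group for $\GL_3$ and studied the modules expected to come from a cubic division algebra.

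Two obstacles stand in the way of a general result. Self-duality is available only when $B\cong B^{\op}$, and the class groups were computed by methods special to small rank. We remove both. In the following statement $\Oc$ is the ring of integers of a sufficiently large finite extension $E/\Q_\ell$, with uniformizer $\varpi$ and residue field $\F$. The remaining notation is defined in Sections \ref{sec:types}, \ref{sec:def} and \ref{sec:hecke}.

\begin{thm}\label{main}
Let $F/F^+$ be a CM extension which is unramified at all finite places, with $F$ containing an imaginary quadratic field. Let $n\ge2$, and let $\ell>2(n+1)$ be a prime, unramified in $F$, such that the places of $F^+$ above $\ell$ split in $F$.

Let $B$ be a central simple $F$-algebra of degree $n$ with an involution of the second kind, whose unitary group $G$ is compact at infinity and quasisplit at the inert places. Let $\Sigma$ be a finite set of split places of $F^+$, prime to $\ell$, outside which $B$ is split. For $v\in\Sigma$ choose a place $w|v$ of $F$ and let $m_v/n$ be the Hasse invariant of $B_w$. Assume that $v\nmid2$ if $B_w\not\cong B_w^{\op}$.

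Let $K=\prod_vK_v$ be hyperspecial outside $\Sigma$, and for $v\in\Sigma$ let $(K_v,\sigma_v)$ be a minimal type, for example the trivial representation of a maximal compact subgroup. Let $\mf$ be a maximal ideal of the Hecke algebra $\T$ of $M(K,\sigma)$, with Galois representation $\rhobar:G_F\to\GL_n(\F)$. Assume that:
\begin{enumerate}
\item $\rhobar(G_F)$ contains $\SL_n(\F_\ell)$;
\item there is an odd prime $p_0\not\equiv0,1\pmod\ell$, totally split in $F$ and not below $\Sigma$, such that at each place above $p_0$ no ratio of two Frobenius eigenvalues of $\rhobar$ equals $p_0$;
\item for each $v\in\Sigma$, either $\rhobar(I_{F_w})$ has order prime to $\ell$ or the local deformation ring $R_v$ is formally smooth.
\end{enumerate}
Then
\[
M(K,\sigma)_{\mf}\cong\Big(\widehat{\bigotimes_{v\in\Sigma}}M_v\Big)\otimes_{\widehat\bigotimes R_v}\T_{\mf},
\]
where $M_v$ is the $R_v$-module of Definition \ref{def:M}, which depends only on $\rhobar|_{G_{F_w}}$ and $m_v$. In particular
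\[
\dim_\F M(K,\sigma)/\mf M(K,\sigma)=\prod_{v\in\Sigma}\dim_\F(M_v\otimes_{R_v}\F).
\]
\end{thm}

The theorem follows from the formula $M_\infty\cong(\widehat\bigotimes M_v)[[x_1,\dots,x_g]]$, which we prove over $\Oc$ and not only modulo $\ell$ (Theorem \ref{thm:structure}).

Here is $M_v$ when $K_v$ is maximal and $\sigma_v$ is trivial. Write $m_v/n=s/d$ in lowest terms. Then $R_v$ parametrizes the closure of the lifts whose monodromy operator $N$ has all Jordan blocks of size $d$. On its regular locus $U$ the kernels of the powers of $N$ define line bundles $\Dc_i=\det(\ker N^i/\ker N^{i-1})$, and
\[
M_v=\Gamma\Big(U,\ \bigotimes_{i=1}^d\Dc_i^{\,\lceil(i-1)s/d\rceil-\lceil is/d\rceil}\Big).
\]
The ring depends only on $d$, but the module can depend on $s$, and for $d>2$ it need not be self-dual (see the end of Section \ref{sec:comp}). It is self-dual if $d\le2$ or if $R_v$ is smooth. Under our global hypotheses this gives the self-duality asked for at the end of the introduction of \cite{Man24}.

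The idea of the proof is as follows. Duality always relates the patched modules of $B$ and $B^{\op}$, so we need a second relation between them. We obtain it one place at a time. Replace $G$ by an inner form which is split at $v$ and has signature $(m_v,n-m_v)$ at one real place. The basic locus of its Shimura variety at $w$ is uniformized by $G$. At the conjugate place $w^c$ it is uniformized by the group in which $m_v$ is replaced by $-m_v$. We show that each of the two patched modules is, generically over the Bernstein variety, a direct summand of the Steinberg part of the patched cohomology of this one variety. We then compute the divisor classes of these summands from the monodromy operator. This determines $M_\infty$ up to torsion classes and certain vertical divisors, and a purity argument shows that both are trivial.

Conditions (1) and (2) serve to apply patching and to control the cohomology of the Shimura variety. Condition (3) is used only in the final purity argument, and we do not know how to remove it. At maximal level it holds at every place where $\rhobar$ is unramified, and it holds automatically in the situation of \cite{Man24}. We do not give a closed formula for the number of generators of $M_v$, and we do not treat levels for which several Jordan types of $N$ occur.

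Several ingredients have precedents. The use of the class group is Manning's. Comparing two bad reductions of Shimura curves goes back to Ribet \cite{Ribet}, and Yang \cite{Yang} used Igusa stacks to study forms on definite unitary groups. Proposition \ref{prop:local} is predicted by the categorical local Langlands conjecture; see \cite{Hansen} for the prediction at the trivial parameter and \cite{ZhuTame,HM} for work on the conjecture. We prove it directly, by a filtration modelled on \cite{BG}. The relation between monodromy and extensions of generalized Steinberg representations is due to Dat \cite{Dat} in the case of Drinfeld's space. The exponents in $M_v$ also appear in the work of Gorsky and Negu\c t on torus knots \cite{GN}.

\subsection*{Outline of the paper}
Part \ref{part:local} is local. Section \ref{sec:types} defines minimal types, Section \ref{sec:def} defines $R_v$ and $M_v$, and Section \ref{sec:bun} realizes the Jacquet--Langlands correspondence on $\Bun_n$. Part \ref{part:global} is global. Sections \ref{sec:hecke} and \ref{sec:patch} collect the facts we need on automorphic forms, Shimura varieties and patching. Section \ref{sec:flip} contains the main argument, and Section \ref{sec:structure} deduces Theorem \ref{main}. Part \ref{part:comp} proves the properties of deformation rings summarized in Theorem \ref{thm:rings}, and is independent of Sections \ref{sec:bun}--\ref{sec:structure}.

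\part{Local Theory}\label{part:local}

Let $L/\Q_p$ be a finite extension with residue field of order $q$, where $p\ne\ell$ and $\ell>n$. Fix a lift $\varphi\in W_L$ of arithmetic Frobenius, a square root of $q$ in $\Oc$, and an isomorphism $\overline E\cong\mathbb C$. Parabolic induction and Jacquet modules are normalized, and $\rec$ is normalized as in \cite{HT}.

\section{Types and the local Langlands correspondence}\label{sec:types}

For an irreducible representation $\tau$ of $W_L$, let $\Sp_k(\tau)$ be the Weil--Deligne representation $\tau\oplus\tau(-1)\oplus\cdots\oplus\tau(1-k)$ in which $N$ kills the first summand and carries every other summand onto the preceding one.

\subsection{Minimal types}
Let $J_m$ be the unit group of the central simple $L$-algebra of degree $n$ and invariant $m/n$, and let $d$ be the denominator of $m/n$. Thus $J_m=\GL_{n/d}(D)$ for a division algebra $D$. We define $\rec$ for $J_m$ by the Jacquet--Langlands correspondence. The cuspidal representations of the groups $\GL_a(D)$ are those with parameter $\Sp_{k(\tau)}(\tau)$, where $k(\tau)=d/\gcd(d,\dim\tau)$ \cite{DKV,Bad}.

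\begin{defn}
Let $\tf$ be a finite collection of pairs $(\tau_j,r_j)$. Here the $\tau_j$ are irreducible representations of $W_L$, no two of which are unramified twists of each other, and $\tau_j(I_L)$ has order prime to $\ell$. Put $k_j=k(\tau_j)$ and assume that $\sum r_jk_j\dim\tau_j=n$.

A Weil--Deligne representation has \emph{type $\tf$} if its Frobenius semisimplification is $\bigoplus_j\bigoplus_{a=1}^{r_j}\Sp_{k_j}(\tau_j\otimes\chi_{j,a})$ for unramified characters $\chi_{j,a}$.

A \emph{minimal type} for $\tf$ is a compact open subgroup $K\subset J_m$ with a smooth representation $\sigma$ on a finite free $\Oc$-module, such that for every irreducible tempered $\pi$ the space $\Hom_K(\sigma,\pi)$ is one dimensional if $\rec(\pi)$ has type $\tf$, and is zero otherwise.
\end{defn}

The trivial representation of $\GL_{n/d}(\Oc_D)$ is a minimal type for $\tf=\{(1,n/d)\}$. If $d=n$ and $\rec(\pi)$ has type $\tf$, then by Clifford theory a lattice in any constituent of $\pi|_{\Oc_D^\times}$ is a minimal type for $\tf$. Inversion identifies $J_m$ with $J_{-m}$ and dualizes parameters. It therefore turns $\sigma^\vee$ into a minimal type $\sigma^{\op}$ for $\tf$ on $J_{-m}$.

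\subsection{Universal multisegments}\label{ssec:multi}
A \emph{multisegment} is a finite list of pairs $(\tau_s,k_s)$, with $\tau_s$ irreducible and $\sum k_s\dim\tau_s=n$. Put $\Lambda=E[t_s^{\pm1}]_s$ and $\kappa=\operatorname{Frac}\Lambda$, and let $\chi_s$ be the unramified character with $\chi_s(\varphi)=t_s$. Set
\[
\Omega=\{(s,i):1\le i\le k_s\},\qquad \phi_{(s,i)}=(\tau_s\otimes\chi_s)(1-i),\qquad\phi=\bigoplus_{\omega\in\Omega}\phi_\omega,
\]
and $n_\omega=\dim\phi_\omega$. Let $\Rc\subset\Z^\Omega$ be the set of vectors $e_{s,i}-e_{s,i+1}$. For $S\subset\Omega$ and $\lambda\in\Z^\Omega$ we write $\phi_S$, $n_S$ and $\lambda(S)$ for the sums over $S$. Fix $f\ge1$ such that $\varphi^f$ acts on each $\phi_\omega$ by a scalar $a_\omega$. These scalars are distinct.

Let $\Pi$ be the representation of $\GL_n(L)$ over $\kappa$ induced from the Steinberg representations with parameters $\Sp_{k_s}(\tau_s\otimes\chi_s)$. For $\emptyset\ne S\subsetneq\Omega$, let $r_S$ be the part with parameter $(\phi_S,\phi_{\Omega\setminus S})$ of the Jacquet functor for the stabilizer of an $n_S$-dimensional subspace. By \cite[Theorem 2.2]{Zel}, the irreducible representations with semisimple parameter $\phi$ are indexed by subsets $\Theta\subset\Rc$, with $\Pi_\emptyset=\Pi$, and
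\begin{equation}\label{eq:jacquet}
r_S(\Pi_\Theta)\ne0\iff\alpha(S)\ge0\text{ for }\alpha\notin\Theta\text{ and }\alpha(S)\le0\text{ for }\alpha\in\Theta.
\end{equation}

For $\alpha=e_{s,i}-e_{s,i+1}$ put $S_\alpha=\{(s,1),\dots,(s,i)\}$. Let $I_\alpha$ be induced from the product of the generic representations with semisimple parameters $\phi_{S_\alpha}$ and $\phi_{\Omega\setminus S_\alpha}$, in this order. There is an exact sequence
\begin{equation}\label{eq:ext}
0\to\Pi\to I_\alpha\to\Pi_{\{\alpha\}}\to0.
\end{equation}
Second adjointness and \eqref{eq:jacquet} give $\Ext^*(I_\alpha,\Pi)=0$. Hence $\Ext^1(\Pi_{\{\alpha\}},\Pi)$ is a line, spanned by the class of \eqref{eq:ext}.

By a \emph{model} of a representation over $\kappa$ we mean a form over $\Lambda$ which is finitely generated as a representation over $E$. The representations above have models, obtained by induction of universal unramified twists and passage to subquotients.

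Let $\Zc$ be the ring of functions on the $E$-scheme of semisimple $n$-dimensional representations of $W_L$. It acts on smooth representations of $J_m$ through the Bernstein centre, and $\phi$ gives a finite map $\Zc\to\Lambda$. Let $\kappa_0$ be the fraction field of its image. The extension $\kappa/\kappa_0$ is Galois, with group generated by permutations of the segments and by unramified twists fixing some $\tau_s$. Its degree is therefore prime to $\ell$.

A type $\tf$ gives the multisegment in which $(\tau_j,k_j)$ is repeated $r_j$ times.

\begin{lemma}\label{lem:PiJ}
For this multisegment, $J_m$ has a unique irreducible representation $\Pi^J$ over $\overline\kappa$ with semisimple parameter $\phi$. For every minimal type $(K,\sigma)$ for $\tf$, the representation $(\cInd_K^{J_m}\sigma[1/\ell])\otimes_\Zc\kappa$ is a $\kappa$-form of $\Pi^J$.
\end{lemma}
\begin{proof}
The description of the cuspidal representations shows that $\phi$ determines the cuspidal support. This support is the generic point of a Bernstein component, where the block has one simple object and no extensions. The multiplicity of $\sigma$ in a representation induced from a cuspidal one is constant on each component. Evaluating it at irreducible unitary members, we find that it is one on this component and zero on the others.
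\end{proof}

We denote this $\kappa$-form by $\Pi^J$ too. Finally, define $\lambda(m)\in\Z^\Omega$ by
\[
\lambda(m)_{s,i}=\lfloor ix_s\rfloor-\lfloor(i-1)x_s\rfloor,\qquad x_s=\frac{m\dim\tau_s}{n}.
\]
The denominator of $x_s$ is $k_s$, so
\begin{equation}\label{eq:lambda}
\lambda(-m)_{s,i}=-\lambda(m)_{s,k_s+1-i},\qquad\lambda(m)+\lambda(-m)=\sum_s(e_{s,k_s}-e_{s,1}).
\end{equation}
We write $\lambda(m)_{j,i}$ for $\lambda(m)_{s,i}$ when $\tau_s=\tau_j$.

\section{Local Galois deformation rings}\label{sec:def}

Let $\rbar:G_L\to\GL_n(\F)$ have framed deformation ring $R^\square$ and universal lift $r^\square$. Let $R(\tf)$ be the reduced quotient corresponding to the Zariski closure of the $\overline E$-points of type $\tf$, and assume that it is nonzero. It defines a union of irreducible components of the reduced, equidimensional scheme $\Spec R^\square$ \cite{Shotton}. Since the $\tau_j(I_L)$ have order prime to $\ell$, the ring $R(\tf)$ is determined by $\rbar$ and $d$.

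Let $\theta_j$ be an irreducible constituent of $\tau_j|_{I_L}$, and let $f_j$ be the number of its Frobenius conjugates. Let $V_j$ be the multiplicity space of $\theta_j$ in the restriction of $r^\square\otimes R(\tf)$ to the prime-to-$\ell$ part of inertia. It is free of rank $k_jr_j$. The element $\varphi^{f_j}$ and the logarithm of a generator of the pro-$\ell$ inertia give operators $\Phi_j$ and $N_j$ on it, with $\Phi_jN_j=q^{f_j}N_j\Phi_j$.

Let $\Nc(k,r,q)$ be the reduced closure, over $\Oc$, of the set of pairs $(\Phi,N)\in\GL_{kr}(\overline E)\times M_{kr}(\overline E)$ such that $\Phi N=qN\Phi$ and all Jordan blocks of $N$ have size $k$. By \cite[Section 2.4.4]{CHT}, $R(\tf)$ is a power series ring over the completed local ring of $\prod_j\Nc(k_j,r_j,q^{f_j})$ at the point $(\overline\Phi_j,\overline N_j)_j$. If $\rbar(I_L)$ has order prime to $\ell$ then all $\overline N_j$ vanish.

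We show in Section \ref{sec:comp} that $R(\tf)$ is regular in codimension one. For such a ring, $\Cl$ denotes the Picard group of the regular locus $U$. The flags $\ker N_j^i$ at the generic points extend over all points of codimension one. They therefore define line bundles $\Dc_{j,i}=\det(\ker N_j^i/\ker N_j^{i-1})$ on $U$.

\begin{defn}\label{def:M}
Put
\[
\Lc(m)=\bigotimes_{j,i}\Dc_{j,i}^{\,\lambda(m)_{j,i}},\qquad M(\rbar,m)=\Gamma(U,\Lc(-m)).
\]
In the global situation, $R_v=R(\tf_v)$ and $M_v=M(\rhobar|_{G_{F_w}},m_v)$.
\end{defn}

As $\bigotimes_i\Dc_{j,i}=\det V_j$ is trivial, $\Lc(m)$ depends only on $m$ modulo $n$.

Now take finitely many such rings $R_v$, and put $R=(\widehat\bigotimes_vR_v)[[x_1,\dots,x_g]]$. Call a prime divisor of $R$ \emph{vertical} if it lies in the zero locus of $\varpi$, or if it fails to dominate the image of $\Spec R_v[1/\ell]$ in $\Spec\Zc_v$ for some $v$.

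\begin{thm}\label{thm:rings}
\begin{enumerate}
\item $R$ is regular in codimension one. The module of sections of $\boxtimes_v\Lc_v(-m_v)$ over its regular locus is $(\widehat\bigotimes M_v)[[x_1,\dots,x_g]]$.
\item The canonical class of $R$ is $\sum_v([\Lc_v(m_v)]+[\Lc_v(-m_v)])$.
\item Suppose that for each $v$ either all $\overline N_{v,j}$ vanish or $R_v$ is formally smooth. Then $\Cl(R)$ has no torsion of order prime to $\ell$, and every vertical prime divisor has class zero.
\end{enumerate}
\end{thm}

This is proved in Section \ref{sec:comp}.

\section{Steinberg representations on $\Bun_n$}\label{sec:bun}

Let $\Bun_n$ be the stack of rank $n$ bundles on the Fargues--Fontaine curve of $L$, and $D(\Bun_n,-)$ the category of \cite{FS}. We use six functors on it as in \cite{HHS}, by way of \cite{SchMot}. Let
\[
i:[*/\GL_n(L)]\to\Bun_n,\qquad j:[*/J_m]\to\Bun_n
\]
be the open immersions of the semistable loci of degrees $0$ and $m$. We identify a representation $\pi$ of $\GL_n(L)$ with $i_!\pi$. Let $\Loc$ be the stack of $n$-dimensional $L$-parameters over $E$, so that $\Oc(\Loc)=\Zc$. We use the following results.
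\begin{itemize}
\item The Hecke operators $T_V$ carry an action of $W_L$ and preserve compact objects and ULA objects. They extend to a monoidal action of the vector bundles on $\Loc$ \cite[IX.2.2, X.1.3]{FS}.
\item For irreducible $\pi$, the ring $\Zc$ acts on $i_!\pi$ or $j_!\pi$ through $\rec(\pi)^{\mathrm{ss}}$ \cite[IX.7.4]{FS}, \cite[Theorem 1.0.3]{HKW}.
\end{itemize}
Here $T=T_{\std}$ is the operator which raises the degree of the support by one. For $n=1$ the second statement is Lubin--Tate theory.

Fix a multisegment. Describing $\Loc$ by Weil--Deligne representations, we see that its fibre over $\phi\in(\Spec\Zc)(\kappa)$ is
\[
\Loc_\phi=[\A^{\Rc}/\Gm^\Omega].
\]
On it, $\std=\bigoplus_\omega\Oc(e_\omega)^{n_\omega}$. The coordinate $N_\alpha$ of $\A^\Rc$ is a section of $\Oc(\alpha)$, and these sections are the components of the monodromy operator.

Let $\Cc$ be the full subcategory of the homotopy category of $D(\Bun_n,\kappa)$ consisting of the compact ULA objects on which $\Zc$ acts through $\phi$. It contains $\Pi_\Theta$ and $I_\alpha$. By linear reductivity,
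\[
\Hom_{\Loc_\phi}(V,V')=\Hom_{\Loc}(V,V')\otimes_\Zc\kappa
\]
for representations $V,V'$ of $\GL_n$. So the direct summands of these bundles on $\Loc_\phi$ act on $\Cc$. In particular $\Oc(\lambda)$ gives an autoequivalence $A_\lambda$ of $\Cc$, and $A_\lambda A_\mu\cong A_{\lambda+\mu}$.

\begin{prop}\label{prop:local}
\begin{enumerate}
\item If $\alpha\in\Rc\setminus\Theta$, then $A_{-\alpha}\Pi_\Theta$ is a shift of $\Pi_{\Theta\cup\{\alpha\}}$.
\item If the multisegment comes from a type $\tf$ for $J_m$, then $A_{\lambda(m)}\Pi$ is a shift of $j_!\Pi^J$.
\end{enumerate}
\end{prop}

All the objects here have endomorphism ring $\kappa$, so for the proof we may replace $\kappa$ by $\overline\kappa$. We shall bound supports using constant terms.

Write $n=n_1+n_2$. Let $\Bun_P$ classify exact sequences $0\to\Ec_1\to\Ec\to\Ec_2\to0$ with $\Ec_a$ of rank $n_a$. It has maps $\mathfrak p$ to $\Bun_n$ and $\mathfrak q$ to $\Bun_{n_1}\times\Bun_{n_2}$. Put
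\[
\CT=\mathfrak q_!\mathfrak p^*(-)\otimes|{\det}_1|^{n_2/2}|{\det}_2|^{-n_1/2}.
\]
Up to a shift on each component this is the functor $\CT_{P!}$ of \cite{HHS}. Let $T_1,T_2$ be the standard Hecke operators of the two factors.

\begin{lemma}\label{lem:triangle}
There is a $W_L$-equivariant exact triangle
\[
T_1\CT(X)[n_2]\to\CT(TX)\to T_2\CT(X)[-n_1].
\]
\end{lemma}
\begin{proof}
Put $\CT^0=\mathfrak q_!\mathfrak p^*$. Consider the stack of diagrams $\Ec_1\subset\Ec\supset\Ec'$ with $\Ec/\Ec'$ of length one. By base change, $\CT^0(TX)$ is the compactly supported direct image of $X(\Ec')[n-1](\frac{n-1}2)$ from this stack.

On the open part where $\Ec_1\not\subset\Ec'$, the bundle $\Ec'$ is an extension of $\Ec_2$ by $\Ec_1\cap\Ec'$, and $\Ec$ is its pushout. This part contributes $T_1\CT^0(X)[n_2](n_2/2)$.

On the closed part, $\Ec'$ is the pullback of $\Ec$ to a modification $\Ec_2'\subset\Ec_2$. For given $\Ec'$ the extensions $\Ec$ form a torsor under $\Ext^1(\Ec_2/\Ec_2',\Ec_1)$, an affine space of dimension $n_1$. This part contributes $T_2\CT^0(X)[-n_1](-n_1/2)$.

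By the case $n=1$ we have $T_a(Y\otimes|\det_a|^b)=T_a(Y)(b)\otimes|\det_a|^b$. So the twist in the definition of $\CT$ removes the Tate twists.
\end{proof}

Let $\psi=(\psi_1,\psi_2)$ be a semisimple parameter of $\GL_{n_1}\times\GL_{n_2}$ over $\kappa$. For $X\in\Cc$, localize $\CT(X)$ at the corresponding maximal ideal of the ring of invariant functions. Let $\delta_\psi(X)\in\Z\cup\{-\infty\}$ be the largest value of $\deg\Ec_1$ on the support of this localization. It exists because $X$ has quasicompact support. Write $\delta_S$ when $\psi=(\phi_S,\phi_{\Omega\setminus S})$.

\begin{lemma}\label{lem:delta}
Let $X\in\Cc$.
\begin{enumerate}
\item $\delta_S(A_\lambda X)=\delta_S(X)+\lambda(S)$.
\item If $X$ is supported in degree $m$ and $\delta_S(X)\le mn_S/n$ for all $S$, then $X$ is extended by zero from the semistable locus.
\item If $X=i_!Y$, then $\delta_S(X)\le0$, with equality if and only if $r_S(Y)\ne0$.
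\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\psi$ and $\omega$. Choose $\xi\in\kappa[W_L]$ acting as $0$ on $\phi_\omega$ and as $1$ on all the other irreducible constituents of $\phi\oplus\psi_1\oplus\psi_2$. Then $(A_{e_\omega}X)^{n_\omega}$ is a summand of $TX$ on which $\xi$ is nilpotent. If $\phi_\omega$ does not occur in $\psi_a$, then $\xi$ is invertible on the localization of $T_a\CT(X)$, because its determinant is a unit there. Lemma \ref{lem:triangle} therefore gives
\[
\delta_\psi(A_{e_\omega}X)\le
\begin{cases}
\delta_\psi(X)+1&\text{always},\\
\delta_\psi(X)&\text{if $\phi_\omega$ does not occur in $\psi_1$},\\
-\infty&\text{if $\phi_\omega$ does not occur in $\psi_1\oplus\psi_2$}.
\end{cases}
\]
Since $A_{e_\omega}$ is an equivalence, $\delta_\psi$ is identically $-\infty$ unless every $\phi_\omega$ occurs in $\psi_1\oplus\psi_2$. In that case $\delta_\psi$ is one of the $\delta_S$, and $\delta_S(A_{e_\omega}X)\le\delta_S(X)+e_\omega(S)$. The composite $\prod A_{e_\omega}^{n_\omega}=T_{\det}$ is translation by $\Oc(1)$, which raises $\delta_S$ by exactly $n_S$. So each inequality is an equality, and (1) follows.

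For (2), suppose that $X$ has a nonzero stalk at an unstable bundle $\Ec$. Let $\Ec_1$ be the first step of its Harder--Narasimhan filtration. The fibre of $\mathfrak q$ over $(\Ec_1,\Ec/\Ec_1)$ is the classifying stack of a positive Banach--Colmez space. So the stalk of $\CT(X)$ there is a shift and twist of the stalk of $X$ at $\Ec$ \cite[V.2]{FS}. Localizing at the parameter of an irreducible subquotient, we find an $S$ with $\delta_S(X)\ge\deg\Ec_1>mn_S/n$.

For (3), a subbundle of $\Oc^n$ has degree at most $0$, and those of degree $0$ come from subspaces of $L^n$. So the degree $0$ part of $\CT(i_!Y)$ is the Jacquet module of $Y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
We use the following observation twice. Let $Y$ be a bounded complex of finite length representations whose constituents are all isomorphic to one irreducible $\pi$. If $\Ext^{<0}(Y,Y)=0$ and $\End(Y)=\kappa$, then $Y$ is a shift of $\pi$. Indeed, the top cohomology maps nontrivially to the bottom cohomology through $\pi$.

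(1) If $\alpha(S)=-1$ then $\delta_S(\Pi_\Theta)\le-1$ by \eqref{eq:jacquet}. So $\delta_S(A_{-\alpha}\Pi_\Theta)\le0$ for every $S$, and $A_{-\alpha}\Pi_\Theta=i_!Y$ for a complex $Y$ of finite length. Lemma \ref{lem:delta} also shows that $r_S(Y)=0$ if $\alpha(S)=1$, or if $\alpha(S)=0$ and $r_S(\Pi_\Theta)=0$. Apply this to the sets $S_\beta$ and their complements, for all $\beta\in\Rc$. By \eqref{eq:jacquet}, every constituent of $Y$ is $\Pi_{\Theta\cup\{\alpha\}}$. As $A_{-\alpha}$ is an equivalence, the observation applies.

(2) Fix $S$ and let $\Theta=\{\alpha:\alpha(S)=-1\}$. By (1) and Lemma \ref{lem:delta},
\[
\delta_S(\Pi)+|\Theta|=\delta_S(\Pi_\Theta)\le0.
\]
In each segment $s$, write $S$ as a union of maximal intervals $[a,b]$. Then $|\Theta|$ is the number of these intervals with $a>1$. The sum of $\lambda(m)$ over $[a,b]$ is $\lfloor bx_s\rfloor-\lfloor(a-1)x_s\rfloor$. This is at most $(b-a+1)x_s$ if $a=1$, and at most $(b-a+1)x_s+1$ in general. Hence
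\[
\delta_S(A_{\lambda(m)}\Pi)\le\lambda(m)(S)-|\Theta|\le mn_S/n.
\]
So $A_{\lambda(m)}\Pi=j_!Y$. Every constituent of $Y$ is $\Pi^J$ by Lemma \ref{lem:PiJ}, and the observation applies again.
\end{proof}

\part{Global Theory}\label{part:global}

We now fix $F,n,\ell,\Sigma,\rhobar$ and the types $\tf_v$ as in Theorem \ref{main}. We do not assume condition (3) until Section \ref{sec:structure}. Since $[F(\zeta_\ell):F]>n$, a central simple $F$-algebra of degree $n$ has no unit of order $\ell$. All stabilizers below therefore have order prime to $\ell$, and levels need not be neat.

\section{Unitary groups and Shimura varieties}\label{sec:hecke}

\subsection{Hecke modules}
A \emph{datum} $\Db=(G,K,\sigma)$ consists of a definite unitary group, a level and minimal types for the $\tf_v$, as in Theorem \ref{main}. The invariants $m_v/n$ may vary, but their denominators $d_v$ are fixed. We identify $G(F^+_v)$ with $B_w^\times=J_{m_v}$, and put
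\[
M(K,\sigma)=\Hom_K\big(\textstyle\bigotimes_{v\in\Sigma}\sigma_v,\ C^\infty(G(F^+)\backslash G(\A_{F^+,f}),\Oc)\big).
\]
The algebra $\T$ is generated by the spherical Hecke operators at the split places whose residue characteristic is not $\ell$ and not below $\Sigma$. For any datum, $\mf$ denotes the ideal determined by $\rhobar$. Replacing $B$ by $B^{\op}$ and $\sigma_v$ by $\sigma_v^{\op}$ gives a datum $\Db^{\op}$ with invariants $-m_v/n$.

We use the following standard consequences of base change and local-global compatibility. See \cite[Section 5]{Lab}, \cite[Proposition 6.5.1]{HKW}, \cite[Proposition 3.4.4]{CHT} and \cite{Car}, and compare \cite[Propositions 6.1 and 6.2]{Man24}.

\begin{prop}\label{prop:aut}
Let $\pi$ be an automorphic representation of $G$, or of one of the groups $\Gb$ below. Suppose that it is cohomological for the trivial coefficient system, is spherical at the inert places and above $\ell$, and has Hecke eigenvalues lifting those of $\rhobar$.
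\begin{enumerate}
\item There is an associated conjugate self-dual lift $\rho_\pi$ of $\rhobar$. It is crystalline with Hodge--Tate weights $0,\dots,n-1$, and is unramified and compatible with base change at the inert places. At a split place $v\nmid\ell$, the representation $\pi_v$ is tempered and $\rho_\pi|_{G_{F_w}}$ corresponds to $\rec(\pi_v\otimes|\det|^{(1-n)/2})$.
\item Let $G$ be definite. A conjugate self-dual cuspidal representation of $\GL_n(\A_F)$ of weight zero, which is unramified at the inert places and transfers locally to $G$, has a unique descent to $G$ with $K_u$-fixed vectors at all inert $u$. It occurs with multiplicity one.
\end{enumerate}
\end{prop}

For $\Gb$ we need the last statement of (1) only at places where $\Gb$ is split.

\subsection{An auxiliary Shimura variety}\label{ssec:sh}
Fix a datum and a place $v\in\Sigma$ with $d_v>2$. Let $p$ be its residue characteristic, and put $L=F^+_v$. Take $m=m_v$ with $0<m<n$, and set
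\[
V=\textstyle\bigwedge^m\std,\qquad e=m(n-m).
\]
There is an inner form $\Gb$ of $G$ which is split at $v$, has signature $(m,n-m)$ at one real place, and agrees with $G$ elsewhere. Indeed, the only obstruction is a parity condition when $n$ is even, and each of the two changes alters the parity by $m$ \cite[Section 2]{Clozel}.

The group $\operatorname{Res}_{F^+/\Q}\Gb$ has a Shimura datum of abelian type whose Hodge cocharacter is $\pm(1^m,0^{n-m})$ at one embedding of $F^+$ and trivial at the others. Its Shimura varieties $\Sh$ are projective of dimension $e$ over $F$. We choose the sign so that $V^\vee$, and not $V$, appears in the next proposition. Since the cocharacter is defined over $F$, the same sign works at all places of $F$.

\begin{prop}\label{prop:igusa}
Let $u\in\{w,w^c\}$, and use $u$ to identify $\Gb(F_v^+)$ with $\GL_n(L)$. Let $K^v$ be a level away from $v$, and $\Xi$ a smooth $\Oc[K^v]$-module of finite cardinality. There is an object $\Fc(\Xi)\in D(\Bun_n,\Oc)$, functorial in $\Xi$ and with an action of the Hecke operators away from $p$, and there are Hecke equivariant isomorphisms
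\begin{align*}
i^*T_{V^\vee}\Fc(\Xi)&\cong\varinjlim_{K_v}R\Gamma(\Sh_{K^vK_v,\overline F},\Xi)[e](e/2),\\
j^*\Fc(\Xi)&\cong C^\infty(G_u(F^+)\backslash G_u(\A_{F^+,f}),\Xi)^{K^v}.
\end{align*}
The first is equivariant for $\GL_n(L)\times W_{F_u}$, and the second for $J_m$. Here $G_u$ is the definite inner form of $\Gb$ which has invariant $m/n$ at $u$ and agrees with $\Gb$ at the finite places other than $v$.
\end{prop}
\begin{proof}
Take the direct image of the local system $\Xi$ from the Igusa stack of \cite{DvHKZ2}, passing from $\Q_p$ to $L$ by \cite[IX.6.3]{FS}. The first isomorphism is the cohomology formula of that paper, which extends \cite[Theorem IV]{DvHKZ1} to abelian type.

The second says that the basic fibre of the Igusa stack is $G_u(F^+)\backslash G_u(\A_{F^+,f})$. Igusa stacks are compatible with products, so we may multiply the group by $\operatorname{Res}_{F_0/\Q}\Gm$, where $F_0\subset F$ is imaginary quadratic. The datum is then of PEL type, as in \cite{RSZ}, and the group satisfies the Hasse principle. The assertion is now the basic uniformization theorem \cite[Theorem 6.30]{RZ}; compare \cite{vHS}. This is where we use that $p$ is odd.
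\end{proof}

By the Hasse principle $G_w\cong G$, whereas $G'=G_{w^c}$ has invariant $-m/n$ at $w$. Transport the level and the types away from $v$ from $G$ to $\Gb$, and from $\Gb$ to $G'$. With $\sigma_v^{\op}$ at $v$, this gives a datum $\Db'$, which we call the \emph{flip} of $\Db$ at $v$. If $d_v\le2$, then $J_{m_v}\cong J_{-m_v}$, and we define the flip by keeping $G$ and replacing $\sigma_v$ by $\sigma_v^{\op}$.

\begin{prop}\label{prop:typic}
Take a level for $\Gb$ which is hyperspecial at the inert places and above $\ell p_0$. Take a coefficient system given by a smooth representation of the other factors on a finite $\Oc$-module. Then the cohomology of $\Sh$ localized at $\mf$ is concentrated in degree $e$. If the coefficients are free over $\Oc$, this cohomology $H$ is torsion free, and
\[
H\cong(\textstyle\bigwedge^m\rho)^\vee\big(-\tfrac{e+m(n-1)}2\big)\otimes H^\circ,
\]
where $\rho$ is the universal deformation of $\rhobar$, the tensor product is over the deformation ring, and $G_F$ acts trivially on $H^\circ$.
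\end{prop}
\begin{proof}
For constant coefficients $\F$, the vanishing follows from condition (2) by the main theorem of \cite{YZ}. For finite coefficients, the Hochschild--Serre spectral sequence then gives vanishing below degree $e$, and Poincar\'e duality gives it above degree $e$. Torsion freeness follows.

For the last assertion we use an argument of Nekov\'a\v r \cite{Nek}. Let $H_\pi\subset H\otimes\overline E$ be a Hecke eigenspace with the Tate twist removed, and put $r=(\bigwedge^m\std)^\vee$. Let $\Gamma$ be the Zariski closure of the image of $G_F$ in $\GL(\rho_\pi)\times\GL(H_\pi)$. The first isomorphism of Proposition \ref{prop:igusa} holds at the unramified split places too. With the Cayley--Hamilton theorem it gives the Eichler--Shimura relation \cite{DvHKZ2}. By Chebotarev's theorem, for every $(g,h)\in\Gamma$ the characteristic polynomial of $r(g)$ kills $h$.

The image $\overline\Gamma$ of $\Gamma$ in $\GL_n$ contains $\SL_n$, because $\operatorname{ad}^0\rhobar$ is irreducible and the Hodge--Tate weights are distinct. The kernel $\Gamma_1$ of $\Gamma\to\overline\Gamma$ is unipotent, so we can choose a section. For $t$ in a dense subset of the diagonal subgroup of $\overline\Gamma$, the eigenvalues of $r(t)$ are distinct. Any lift of such a $t$ acts semisimply on $H_\pi$, with eigenvalues among those of $r(t)$.

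As $r$ is minuscule, it follows that $H_\pi$ is a sum of copies of $r$ as a representation of $\overline\Gamma$. It also follows that the diagonal subgroup fixes no nonzero vector in $\operatorname{Lie}\Gamma_1\subset\End(H_\pi)$. But this is a representation of $\mathrm{PGL}_n$, and every nonzero one has a zero weight. So $\Gamma_1=1$.

Thus the group algebra of $G_F$ acts on the twist of $H$ through its image in $\End(r\circ\rho)$. This image is the whole matrix algebra, as $\bigwedge^m\rhobar$ is absolutely irreducible. Morita equivalence gives the result.
\end{proof}

\section{Patching}\label{sec:patch}

Choose sets $Q_N$ of Taylor--Wiles primes as in \cite{Thorne}, avoiding $p_0$ and the residue characteristics of $\Sigma$, and fix a nonprincipal ultrafilter. The Fontaine--Laffaille deformation rings are formally smooth, so the patched rings are
\[
R_\infty^\square=\Big(\widehat{\bigotimes_{v\in\Sigma}}R_v^\square\Big)[[x_1,\dots,x_g]]\twoheadrightarrow R_\infty=\Big(\widehat{\bigotimes_{v\in\Sigma}}R_v\Big)[[x_1,\dots,x_g]].
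\]
Let $S_\infty$ be the power series ring in the diamond and framing variables. The sequence $M_N$ of framed Hecke modules at the levels $Q_N$ is patched to
\[
M_\infty=\varprojlim_\af\ \mathcal U(M_N/\af M_N),
\]
where $\af$ runs over the open ideals of $S_\infty$ and $\mathcal U$ is the ultraproduct; see \cite[Section 4]{Man21}. We use the same choices for all data and all Shimura varieties.

\begin{thm}\label{thm:patch}
Let $\Db=(G,K,\sigma)$ be a datum.
\begin{enumerate}
\item $M_\infty(\Db)$ is a maximal Cohen--Macaulay $R_\infty$-module of rank one on every component, and $M_\infty(\Db)\otimes_{R_\infty}\T_\mf\cong M(K,\sigma)_\mf$.
\item $[M_\infty(\Db)]+[M_\infty(\Db^{\op})]$ is the canonical class in $\Cl(R_\infty)$.
\item Up to isomorphism, $M_\infty(\Db)$ depends only on the invariants $m_v/n$ and the types $(K_v,\sigma_v)$ for $v\in\Sigma$.
\end{enumerate}
\end{thm}
\begin{proof}
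(1) Apart from the possibility of rank zero, this follows from Proposition \ref{prop:aut} by the usual argument; see \cite[Theorem 7.2]{Man24}. By \cite[Theorem 4.4.1]{BLGGT}, $\rhobar$ has an automorphic lift of weight zero which is unramified outside $\Sigma$ and $\ell$, is crystalline, and lies on any chosen components of the $R_v$. By temperedness it lies on no other component and has type $\tf_v$. It descends to $G$, so every component is in the support.

(2) Summation over the Shimura set gives a perfect Hecke equivariant pairing between the modules for $\Db$ and $\Db^{\op}$, compatible with the Taylor--Wiles levels \cite[Section 5.2]{CHT}. It patches to an $R_\infty$-linear isomorphism $M_\infty(\Db^{\op})\cong\Hom_{S_\infty}(M_\infty(\Db),S_\infty)$, as in \cite[Proposition 6.5 and Theorem 7.2]{Man24}.

(3) The Hasse principle determines $G$, and conjugating $K$ by $G(\A_{F^+,f})$ or by $G^{\mathrm{ad}}(F^+)$ does not change the module. This suffices when $n$ is odd. When $n$ is even, each inert place has two conjugacy classes of hyperspecial subgroups, and $G^{\mathrm{ad}}(F^+)$ switches them at any even set of inert places. It is therefore enough to find one inert place $u$ at which switching does not change the module.

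There are Hecke operators between the two levels at $u$ whose composites act by a power of $q_u$ times $\prod_{i=1}^{n/2}(\beta_i+2+\beta_i^{-1})$. Here the $\beta_i^{\pm1}$ are the Satake parameters of the base change \cite[Proposition B.3.5]{LTXZZ}. Extend $\rhobar$ to $G_{F^+}$ with values in the group $\Gc_n$ of \cite{CHT}, and let $A\in\GL_n(\F)$ be the matrix part of the image of Frobenius at $u$. Then the $\beta_i^{\pm1}$ reduce to the eigenvalues of $-A\,{}^tA^{-1}$. So the operators are isomorphisms, at all Taylor--Wiles levels, if $A-{}^tA$ is invertible.

By Chebotarev's theorem we may replace $A$ by $gA$ for any $g\in\SL_n(\F_\ell)$. The Pfaffian of $gA-{}^t(gA)$ is a nonzero homogeneous polynomial in $g$ of degree $n/2<\ell$. If it vanished on $\SL_n(\F_\ell)$, it would vanish on every product of root subgroups, hence on $\SL_n$, hence identically. So a suitable $u$ exists.
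\end{proof}

Return to the situation of Section \ref{ssec:sh}. Keep the types away from $v$, patch at each pro-$p$ level at $v$, take the union, and invert $\ell$. From $G$ we get a smooth representation $M^v_\infty$ of $J_m$ over $R_\infty^\square[1/\ell]$, with
\[
\Hom_{K_v}(\sigma_v,M^v_\infty)=M_\infty(\Db)[1/\ell].
\]
By the vanishing in Proposition \ref{prop:typic}, the modules $H$ are free over the diamond operators and can be patched in the same way. From $H(e/2)$ and $H^\circ$ we get smooth representations $H_\infty$ and $H^\circ_\infty$ of $\Gb(F_v^+)$. The invariants of all these representations under a compact open subgroup are finitely generated over $R^\square_\infty[1/\ell]$. For $u\in\{w,w^c\}$ we have
\begin{equation}\label{eq:H}
H_\infty\cong(\textstyle\bigwedge^m\phi_u^\square)^\vee\otimes H_\infty^\circ
\end{equation}
as representations of $\Gb(F_v^+)\times W_{F_u}$, where $\phi^\square_w=r_v^\square(\frac{n-1}2)$ and $\phi^\square_{w^c}=(\phi^\square_w)^\vee$. The module $H^\circ_\infty$ is the same for both places.

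The modules being patched are torsion free. So any identity between elements of $R_v^\square[1/\ell]$ and Hecke operators at $v$ which holds on automorphic forms at all levels $Q_N$ holds after patching. For example, the action of $\Zc$ through the Bernstein centre agrees with its action through $\phi^\square_w$.

\section{Changing a Hasse invariant}\label{sec:flip}

Keep the notation of Section \ref{ssec:sh}, and take $u=w$. For a multisegment as in Section \ref{ssec:multi}, put
\[
\Yc=\Spec(R^\square_\infty[1/\ell]\otimes_\Zc\kappa).
\]
The representation $\phi_w^\square$ gives a map $\Yc\to\Loc_\phi$. Let $D_\alpha\subset\Yc$ be the zero locus of $N_\alpha$.

\subsection{A patching functor on $\Bun_n$}
Consider the objects $T_Vi_!Y$ and $j_!Y'$, where $Y$ and $Y'$ are representations over $\kappa$ with models $Y_\Lambda$ and $Y'_\Lambda$. Let $\Cc'$ be the full additive subcategory of the homotopy category of $D(\Bun_n,\kappa)$ generated by their shifts and direct summands.

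\begin{prop}\label{prop:functor}
There is a contravariant $\kappa$-linear functor $\Pc^*$ from $\Cc'$ to graded coherent sheaves on $\Yc$, compatible with shifts, with natural isomorphisms
\begin{align*}
\Pc^*(T_Vi_!Y)&=\Ext^*_{\GL_n(L)}(Y_\Lambda,H_\infty)\otimes_\Lambda\kappa,\\
\Pc^*(j_!Y')&=\Ext^*_{J_m}(Y'_\Lambda,M^v_\infty)\otimes_\Lambda\kappa.
\end{align*}
The $\Ext$ groups are taken over $E$, and the first isomorphism is $W_L$-equivariant. Moreover $\End_{\Loc}(V)$ acts on $\Ext^*(Y_\Lambda,H_\infty)$, compatibly with $\Pc^*$ and with long exact sequences.
\end{prop}
\begin{proof}
First let $X=T_Vi_!Y\oplus j_!Y'$, with $Y,Y'$ bounded complexes of finite sums of representations compactly induced from the trivial representation $\Oc$ of pro-$p$ subgroups. For an open ideal $\af$ and $N$ large, apply Proposition \ref{prop:igusa} to $\Xi=(\bigotimes_{v'\ne v}\sigma_{v'}^\vee)\otimes S_\infty/\af$, with the level at $Q_N$ acting through the diamond operators.

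Let $P^i_{N,\af}(X)$ be the summand of $\Hom(X,\Fc(\Xi)[i])$ cut out by $\mf$ and by the usual Hecke operators at $Q_N$. By adjunction and Proposition \ref{prop:typic}, it is the sum of two groups $\Ext^i$, from $Y$ and from $Y'$ into the modules being patched, taken modulo $\af$. So it is finite, of order bounded independently of $N$.

A morphism between two such objects $X$ induces a map commuting with $S_\infty$ and with the Hecke operators. These generate the image of the framed global deformation ring, so the map is $R^\square_\infty$-linear. Hence $X\mapsto\varprojlim_\af\mathcal U(P^i_{N,\af}(X))$ is a functor to $R^\square_\infty$-modules. Ultraproducts and inverse limits of finite groups are exact, so its values are the $\Ext$ groups into the patched modules.

The objects $X$ are compact, so their morphisms commute with inverting $\ell$. Passing to summands, we obtain the functor for all finitely generated representations $Y,Y'$ over $E$, as these have finite resolutions by finitely generated projectives. This gives the action of $\End_{\Loc}(V)$.

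Finally, apply this functor to models, by restriction of scalars from $\Lambda$ to $E$. A model is a finitely generated representation of the product of the group with a lattice, so it is also compact over $\Lambda$. Morphisms over $\kappa$ are therefore obtained from morphisms over $\Lambda$ by tensoring with $\kappa$. This defines $\Pc^*$.
\end{proof}

\begin{lemma}\label{lem:support}
$\Pc^*(T_VI_\alpha)$ is supported on $D_\alpha$.
\end{lemma}
\begin{proof}
Let $P$ be the parabolic from which $I_\alpha$ is induced. Let $g_1,g_2$ be the characteristic polynomials of $\varphi^f$ on the two factors of a parameter of its Levi subgroup. Their coefficients lie in the Bernstein centre of the Levi. Let $\Psi=\phi^\square_w(\varphi^f)$, let $N$ be the monodromy operator of $\phi^\square_w$, and consider the matrix
\[
\operatorname{Res}(g_1,g_2)\cdot g_2(\Psi)\,N\,g_1(\Psi).
\]
Let $\pi_v$ be a local component of an automorphic representation contributing at some level $Q_N$. It is induced from Steinberg representations. Let $\pi_1\otimes\pi_2$ be a constituent of its Jacquet module for the opposite parabolic $\overline P$. By the geometric lemma, the cuspidal support of $\pi_2$ is a union of initial parts of the segments of $\pi_v$. If $g_1$ and $g_2$ are coprime at this constituent, then $\im g_1(\Psi)=\ker g_2(\Psi)$ is therefore stable under $N$. So the matrix vanishes on every constituent.

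The Jacquet module has length at most $n!$, so it is killed by the $n!$-th power of each entry. The Jacquet module at a given level is represented by a finitely generated projective, so this is an identity between elements of $R_v^\square[1/\ell]$ and matrices of Hecke operators. It thus holds for $H_\infty$. By second adjointness, these powers kill $\Pc^*(T_VI_\alpha)$. On $\Yc$, at the parameter $(\phi_{S_\alpha},\phi_{\Omega\setminus S_\alpha})$, the entries generate the ideal of $D_\alpha$.
\end{proof}

\subsection{Weights}
On $\Loc_\phi$ we have $V=\bigoplus_\lambda V_\lambda$, with $V_\lambda=\Oc(\lambda)^{c_\lambda}$ and $c_\lambda=\prod_\omega\binom{n_\omega}{\lambda_\omega}$. The sum is over the \emph{weights}: the $\lambda$ with $0\le\lambda_\omega\le n_\omega$ and $\lambda(\Omega)=m$. Put
\[
\Pc^*(\lambda)=\Pc^*(A_\lambda\Pi),\qquad\Hc^*=\Ext^*(\Pi_\Lambda,H^\circ_\infty)\otimes_\Lambda\kappa.
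\]
By \eqref{eq:H} there is a $W_L$-equivariant isomorphism
\begin{equation}\label{eq:sum}
\bigoplus_\lambda\Pc^*(\lambda)^{c_\lambda}\cong\bigoplus_\lambda V_\lambda^\vee\otimes\Hc^*.
\end{equation}
We do not know that it matches the individual summands, and the argument does not need this.

Group the weights into \emph{classes} according to their sums over the segments. Each class has a largest element $\lambda^+$ and a smallest element $\lambda^-$. Every weight in the class is joined to both by a chain of weights with successive differences in $\Rc$. The element $\varphi^f$ acts on $V_\lambda$ by $\prod a_\omega^{\lambda_\omega}$. This scalar determines the class of $\lambda$, and it distinguishes $\lambda^\pm$ from all other weights. So \eqref{eq:sum} restricts to the sums over each class, and
\begin{equation}\label{eq:extreme}
\Pc^*(\lambda^\pm)^{c_{\lambda^\pm}}\cong V^\vee_{\lambda^\pm}\otimes\Hc^*.
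\end{equation}

By Proposition \ref{prop:local}(1), $\Pi_{\{\alpha\}}[-1]\cong A_{-\alpha}\Pi[s_\alpha]$ for some integer $s_\alpha$. If $\lambda$ and $\lambda-\alpha$ are weights, then \eqref{eq:ext} gives a long exact sequence
\begin{equation}\label{eq:les}
\Pc^i(A_\lambda I_\alpha)\to\Pc^i(\lambda)\xrightarrow{u_{\lambda,\alpha}}\Pc^{i-s_\alpha}(\lambda-\alpha)\to\Pc^{i+1}(A_\lambda I_\alpha).
\end{equation}
By Lemma \ref{lem:support}, $u_{\lambda,\alpha}$ is an isomorphism away from $D_\alpha$.

\begin{lemma}\label{lem:generic}
Let $\eta\in\Yc$ lie on no $D_\alpha$, and suppose that $\Hc^*_\eta$ has finite length. Then $\Pc^i(\lambda)_\eta$ and $\Hc^i_\eta$ have the same length for all $i$ and all weights $\lambda$. If $\Hc^*_\eta\ne0$, then $s_\alpha=0$ whenever $\alpha$ is a difference of two weights.
\end{lemma}
\begin{proof}
Let $h(z)=\sum_i\operatorname{length}(\Hc^i_\eta)z^i$. By \eqref{eq:extreme} and \eqref{eq:les}, the corresponding polynomial for $\Pc^*(\lambda)_\eta$ is $z^{s(\lambda)}h(z)$, where $s(\lambda^+)=0$ and $s(\lambda-\alpha)=s(\lambda)-s_\alpha$. Now \eqref{eq:sum} gives $h(z)\sum c_\lambda z^{s(\lambda)}=h(z)\sum c_\lambda$. So $h=0$ or all $s(\lambda)$ vanish.
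\end{proof}

\subsection{Orders of vanishing}
From now on the multisegment is the one attached to $\tf_v$, and we consider only the class of $\lambda(m)$. Put
\[
\Yc_0=\Spec(R_\infty[1/\ell]\otimes_\Zc\kappa)\subset\Yc.
\]
The ring $R^\square_\infty$ is a power series ring over a completed local ring of a product of reduced schemes of framed parameters. The fibre over $\phi$ of the factor at $v$ is smooth, and the $N_\alpha$ cut out a normal crossings divisor on it. It follows that $\Yc_0$ is a union of components of $\Yc$. If $y$ is a generic point of $\Yc_0\cap D_\alpha$, then $\Oc_{\Yc,y}=\Oc_{\Yc_0,y}$ is a discrete valuation ring with uniformizer $N_\alpha$, and $y$ lies on no other $D_\beta$.

By Lemma \ref{lem:PiJ}, $\Pc^*(j_!\Pi^J)$ is concentrated in degree zero, where it is
\[
\Hom_{\kappa_0}(\kappa,M_\infty(\Db)[1/\ell]\otimes_\Zc\kappa_0)\cong M_\infty(\Db)|_{\Yc_0}.
\]
So by Proposition \ref{prop:local}(2),
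\begin{equation}\label{eq:basic}
\Pc^*(\lambda(m))\text{ is }M_\infty(\Db)|_{\Yc_0},\text{ placed in a single degree }i_0.
\end{equation}

The sum of $\lambda(m)$ over a segment lies strictly between $0$ and the dimension of that segment. Hence $\lambda^+-\lambda^-=\sum b_\alpha\alpha$ with every $b_\alpha>0$. Lemma \ref{lem:generic}, applied at the generic points of $\Yc_0$, shows that every $s_\alpha$ is zero. It also shows that $\Hc^*$ and all $\Pc^*(\lambda)$ are generically of rank one and in degree $i_0$.

Let $y$ be as above. For a map of graded $\Oc_{\Yc,y}$-modules which is generically an isomorphism, define its \emph{index} to be
\[
\sum_i(-1)^{i-i_0}(\operatorname{length}\operatorname{coker}^i-\operatorname{length}\ker^i).
\]
The index is additive under composition.

\begin{prop}\label{prop:index}
At a generic point $y$ of $\Yc_0\cap D_\alpha$, every $u_{\lambda,\alpha}$ has index one.
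\end{prop}
\begin{proof}
We first show that the index does not depend on $\lambda$. By \eqref{eq:les} it is, up to a fixed sign, the Euler characteristic of $\Pc^*(A_\lambda I_\alpha)_y$, which has finite length by Lemma \ref{lem:support}.

Cut the segment containing $\alpha$ into two at $\alpha$. This gives a new multisegment with the same set $\Omega$, the same weights, and $\Rc'=\Rc\setminus\{\alpha\}$. We mark its objects with primes. We have $\Lambda'=\Lambda[t^{\pm1}]$, where $t$ twists the part $S_\alpha$, and we can choose models so that
\[
0\to\Pi'_{\Lambda'}\xrightarrow{t-1}\Pi'_{\Lambda'}\to I_{\alpha,\Lambda}\to0
\]
is exact. Let $\Lambda''$ be the localization of $\Lambda'$ at $(t-1)$. The eigenvalues $a'_\omega$ remain distinct in its residue field $\kappa$. So the decomposition of $V$ into weight spaces is given by idempotents of $\End_{\Loc}(V)\otimes_\Zc\Lambda''$.

Let $\Gc^i_\lambda$ be the stalk at $y$ of the $\lambda$-part of $\Ext^i(\Pi'_{\Lambda'},H_\infty)\otimes_{\Lambda'}\Lambda''$. We have a long exact sequence
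\[
\Pc^i(A_\lambda I_\alpha)_y^{c_\lambda}\to\Gc^i_\lambda\xrightarrow{t-1}\Gc^i_\lambda\to\Pc^{i+1}(A_\lambda I_\alpha)_y^{c_\lambda}.
\]
Hence the modules $\Gc^i_\lambda$, for all weights $\lambda$, have dimension at most one. Let $\eta$ run over the generic points of the one dimensional components of their supports. These lie in $\Yc'$. They lie on no $D'_\beta$ with $\beta\in\Rc'$, because they specialize to $y$. By \cite[Lemma A.2.7]{Fulton} and d\'evissage, $c_\lambda$ times the Euler characteristic in question equals
\[
-\sum_\eta\operatorname{ord}_{\overline\eta}(t-1)\sum_i(-1)^i\operatorname{length}(\Gc^i_\lambda)_\eta.
\]
By Lemma \ref{lem:generic} for the new multisegment, $\operatorname{length}(\Gc^i_\lambda)_\eta=c_\lambda\operatorname{length}(\Hc'^{\,i}_\eta)$. So the index has a value $\nu$ independent of $\lambda$.

We now compute $\nu$ using monodromy. The section $N_\alpha$ gives an element of
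\[
\Hom(A_{-\alpha}\Pi,\Pi)=\Ext^1(\Pi_{\{\alpha\}},\Pi),
\]
which is $\gamma_\alpha$ times the class of \eqref{eq:ext} for some $\gamma_\alpha\in\kappa$. Put $b=\sum b_\beta$ and $c=c_{\lambda^+}=c_{\lambda^-}$. The $b$-th power of the monodromy operator of $V$ maps $V_{\lambda^-}$ to $V_{\lambda^+}$. By $\Gm^\Omega$-equivariance this map is $\prod N_\beta^{b_\beta}$ times a constant $c\times c$ matrix. The matrix is invertible by the representation theory of $\mathfrak{sl}_2$.

The monodromy operator is given by an element of $\kappa[W_L]$. So we can compute the induced map $\Pc^*(\lambda^+)^c\to\Pc^*(\lambda^-)^c$ on either side of \eqref{eq:extreme}. On the right side it is generically an isomorphism, and its index at $y$ is $cb_\alpha$. On the left side it is an invertible constant matrix times a composite of maps $\gamma_\beta u_{\lambda,\beta}$, with $b_\beta$ factors for each $\beta$. Hence no $\gamma_\beta$ is zero, and the index is $cb_\alpha\nu$. So $\nu=1$.
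\end{proof}

Define the \emph{defect} of a datum to be
\[
\partial(\Db)=[M_\infty(\Db)]-\sum_{v\in\Sigma}[\Lc_v(-m_v)]\in\Cl(R_\infty).
\]

\begin{thm}\label{thm:flip}
Let $\Db'$ be the flip of $\Db$ at any $v\in\Sigma$. Then some multiple of $\partial(\Db)-\partial(\Db')$ by an integer prime to $\ell$ is a sum of classes of vertical divisors.
\end{thm}
\begin{proof}
The scheme $\Yc_0$ is finite flat of degree $[\kappa:\kappa_0]$, which is prime to $\ell$, over a localization of $\Spec R_\infty$. The prime divisors removed by this localization are vertical. Taking norms, it is enough to show that the pullback of $\partial(\Db)-\partial(\Db')$ to $\Cl(\Yc_0)$ is killed by an integer prime to $\ell$. The pullback of $\Lc_v(\pm m_v)$ is $\Oc(\lambda(\pm m_v))$.

If $d_v\le2$, then $\Lc_v(m_v)\cong\Lc_v(-m_v)$, and the two patched modules have isomorphic pullbacks by Lemma \ref{lem:PiJ}. So suppose that $d_v>2$.

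Away from the $D_\alpha$, each $\Pc^*(\lambda)$ is isomorphic to $\Pc^*(\lambda(m))$. By \eqref{eq:basic} and \eqref{eq:extreme}, the $\Pc^*(\lambda)$ and $\Hc^*$ are therefore modules over $\Oc_{\Yc_0}$ near every point of $\Yc_0$ of codimension at most one. Let $c_1$ denote the alternating sum of the determinant classes, with sign $+$ in degree $i_0$. By Proposition \ref{prop:index},
\[
c_1(\Pc^*(\lambda-\alpha))-c_1(\Pc^*(\lambda))=[D_\alpha]=[\Oc(\alpha)].
\]
So $c_1(\Pc^*(\lambda))+[\Oc(\lambda)]$ is constant on the class of $\lambda(m)$. Evaluating at $\lambda(m)$ and at $\lambda^+$ gives
\begin{equation}\label{eq:w}
c\big([M_\infty(\Db)]+[\Oc(\lambda(m))]\big)=c\cdot c_1(\Hc^*).
\end{equation}

Now repeat this section with $w^c$ in place of $w$. The group $G$ is replaced by $G'$. The representations $\Pi$ and $H^\circ_\infty$ of $\Gb(F^+_v)$ are unchanged, and so is $\Hc^*$. The parameter is dualized, so $\Oc(e_{s,i})$ is replaced by $\Oc(-e_{s,k_s+1-i})$. By \eqref{eq:lambda} we obtain
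\begin{equation}\label{eq:wc}
c\big([M_\infty(\Db')]+[\Oc(\lambda(-m))]\big)=c\cdot c_1(\Hc^*).
\end{equation}
Subtracting \eqref{eq:wc} from \eqref{eq:w} gives $c(\partial(\Db)-\partial(\Db'))=0$ on $\Yc_0$. The integer $c$ is a product of binomial coefficients $\binom{n_\omega}{\lambda_\omega}$, so it is prime to $\ell$.
\end{proof}

\section{The structure of $M_\infty$}\label{sec:structure}

\begin{thm}\label{thm:structure}
For every datum $\Db$, some multiple of $\partial(\Db)$ by an integer prime to $\ell$ is a sum of classes of vertical divisors. If condition (3) of Theorem \ref{main} holds, then
\[
M_\infty(\Db)\cong\Big(\widehat{\bigotimes_{v\in\Sigma}}M_v\Big)[[x_1,\dots,x_g]].
\]
\end{thm}
\begin{proof}
Flip $\Db$ once at each place of $\Sigma$. The result has the invariants and types of $\Db^{\op}$, so it has the same patched module by Theorem \ref{thm:patch}(3). By Theorem \ref{thm:flip}, a multiple of $\partial(\Db)-\partial(\Db^{\op})$ by an integer prime to $\ell$ is vertical. By Theorem \ref{thm:patch}(2) and Theorem \ref{thm:rings}(2),
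\[
\partial(\Db)+\partial(\Db^{\op})=0.
\]
As $\ell$ is odd, the first assertion follows.

Under condition (3), Theorem \ref{thm:rings}(3) now gives $\partial(\Db)=0$. A maximal Cohen--Macaulay module equals its module of sections over the complement of a closed set of codimension at least two. So Theorem \ref{thm:rings}(1) gives the isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Tensor the isomorphism of Theorem \ref{thm:structure} with $\T_\mf$, and then with $\F$, and use Theorem \ref{thm:patch}(1).
\end{proof}

\part{Computations}\label{part:comp}

\section{The spaces $\Nc(k,r,q)$}\label{sec:comp}

It remains to prove Theorem \ref{thm:rings}. We do not find equations for the deformation rings. We show that up to codimension two they come from a vector bundle over a complete intersection.

\subsection{A model in codimension one}
Put $\Nc=\Nc(k,r,q)$ and $h=kr$. Let $Z$ be the smooth $\Oc$-scheme of monic polynomials $g(T)$ of degree $r$ with invertible constant term. Let $g_i$ be the monic polynomial whose roots are $q^{1-i}$ times those of $g$. Define
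\[
W=\{(\Phi,g)\in\GL_h\times Z:\det(T-\Phi)=g_1g_2\cdots g_k\},
\]
and let $W^\reg$ be the open set where $\Phi$ is regular, that is, has a cyclic vector.

We use the standard properties of the characteristic polynomial map. They show that $W\to Z$ is a flat complete intersection with normal, geometrically integral fibres. Also $W^\reg$ is smooth over $Z$, and its complement has codimension at least two in each fibre. Over the generic point of $Z$ the polynomial $g_1\cdots g_k$ is separable, so the complement is empty there. Hence
\begin{equation}\label{eq:codim}
\operatorname{codim}(W\setminus W^\reg)\ge3.
\end{equation}

On $W^\reg$, the underlying bundle $V$ is an invertible module over $\Oc_W[T]/(g_1\cdots g_k)$. Let $V_i$ be the subbundle killed by $g_1\cdots g_i$. Let $\Eb\to W^\reg$ be the space of maps $N:V/V_1\to V_{k-1}$ with $\Phi N=qN\Phi$. After substituting $qT$ for $T$ on the target, source and target are invertible modules over $\Oc_W[T]/(g_2\cdots g_k)$, and $\Eb$ is the module of homomorphisms between them.

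So $\Eb$ is a vector bundle of rank $r(k-1)$, and it is smooth of relative dimension $h^2$ over $\Oc$. We have $N(V_i)\subset V_{i-1}$. On the open set $\Eb^\circ$ of isomorphisms, which is dense in every fibre, $N$ has $r$ Jordan blocks of size $k$ and $V_i=\ker N^i$.

\begin{lemma}\label{lem:model}
$\Nc$ is regular in codimension one, and its normalization is $\Spec\Gamma(\Eb,\Oc)$, in which the complement of $\Eb$ has codimension at least two. The canonical bundle of $\Eb$ is $\Dc_k\otimes\Dc_1^{-1}$.
\end{lemma}
\begin{proof}
Over an algebraically closed field, consider the pairs with $\Phi N=qN\Phi$ such that $N$ has $r_i$ Jordan blocks of size $i$. For fixed $N$, the possible $\Phi$ form a coset of the centralizer of $N$. So these pairs form an irreducible variety of dimension $h^2$.

The centralizer is an extension of $\prod\GL_{r_i}$ by a connected unipotent group, where $\GL_{r_i}$ acts on $(\ker N\cap\im N^{i-1})/(\ker N\cap\im N^i)$. Prescribing the characteristic polynomials of $\Phi$ on these spaces therefore cuts out an irreducible variety of dimension $h^2-\sum r_i$. The characteristic polynomial of $\Phi$ leaves finitely many choices for them.

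Let $\Nc'$ be the closure of $\Eb$ in $W\times M_h$. It is finite and surjective over $\Nc$, and $N^k=0$ on it. Over the open set of $\Nc$ where $N$ has exactly $r$ blocks, $g$ is the characteristic polynomial of $\Phi$ on $\ker N$, so $\Nc'\to\Nc$ is an isomorphism there. Elsewhere $N$ has more than $r$ blocks.

The count above shows that the fibres of $\Nc'\setminus\Eb^\circ$ over $Z$ have dimension less than $h^2-r$. So a point of codimension one of $\Nc'$ lies in $\Eb^\circ$ or over the generic point of $Z$. Over that point $\Nc'=\Eb$, and $\Nc'\to\Nc$ is again an isomorphism, because $g$ is a rational function of $g_1\cdots g_k$. This proves the first assertion.

The canonical bundle of the complete intersection $W$ is trivial. Taking the norm from $\Oc_W[T]/(g_2\cdots g_k)$ gives
\[
\det\Eb=\det V_{k-1}\otimes\det(V/V_1)^{-1}=\Dc_1\otimes\Dc_k^{-1}.
\]
This proves the second.
\end{proof}

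\begin{proof}[Proof of Theorem \ref{thm:rings}(1) and (2)]
All these schemes are flat over $\Oc$, so the statements of Lemma \ref{lem:model} pass to products. They pass to completions by excellence. The sections of an exterior product of line bundles on a product of spaces $\Eb$ form the tensor product of the modules of sections, as these are flat over $\Oc$. With flat base change this gives (1). Part (2) follows from the lemma and \eqref{eq:lambda}.
\end{proof}

\subsection{Class groups}
Assume the hypothesis of Theorem \ref{thm:rings}(3). Let $Z$, $W$ and $\Eb$ now denote the products of the above spaces over all $(v,j)$ for which $R_v$ is not formally smooth. Treat the other $R_v$ as part of the power series variables.

The ring $\Gamma(\Eb,\Oc)$ is graded by the degree in $N$, and its part of degree zero is $\Oc(W)$. As $\overline N=0$, the points of the normalization above $(\overline\Phi,\overline N)$ correspond to the points of $W$ above $\overline\Phi$. We may assume that these are rational over $\F$.

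Fix one of them. Let $C_0$ and $B_0$ be the completed local rings of $W$ and $Z$, with the power series variables adjoined to both. Let $U_0\subset\Spec C_0$ be the preimage of $W^\reg$, and put
\[
C_i=\Gamma(U_0,\Sym^i\Eb^\vee),\qquad C=\bigoplus_{i\ge0}C_i,\qquad A=\prod_{i\ge0}C_i.
\]
The rings $C$ and $A$ are normal noetherian domains. The normalization of $R$ is the product of the rings $A$, and $\Cl(R)=\prod\Cl(A)$.

\begin{proof}[Proof of Theorem \ref{thm:rings}(3)]
A vertical prime divisor of $A$ lies in the zero locus of a nonzero element of the regular local ring $B_0$, hence of a prime element $b\in B_0$. It is enough to show that $A/bA$ is a domain.

Let $B_1$ be the normalization of $B_0/b$. The ring $C_0\otimes_{B_0}B_1$ is local, and it is normal because $W\to Z$ is flat with geometrically normal fibres. So it is a domain, and so is its subring $C_0/b$. The pullback of $\Eb$ to $U_0$ contains all points of codimension one of $\Spec C$, and $b$ cuts out an integral divisor on it. As $C$ is normal, $C/bC$ is a domain. Considering terms of lowest degree, we see that $A/bA=\prod C_i/bC_i$ is a domain too.

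Next suppose that $\Lc\in\Cl(A)$ has prime order $p'\ne\ell$. Choose a trivialization of its $p'$-th power. The sum $A'$ of the reflexive powers $\Lc^{(i)}$, for $0\le i<p'$, is then a domain of degree $p'$ over $A$. It is a $\mu_{p'}$-torsor over the regular locus of $A$, which contains the zero section $U_0$.

By \eqref{eq:codim} and Grothendieck's purity theorem for complete intersections \cite[X.3.4]{SGA2}, the restriction of this torsor to $U_0$ extends to $\Spec C_0$. So it is given by a unit of $C_0$. After rescaling the trivialization by this unit, the torsor has a section over $U_0$. As the torsor is \'etale, the section extends to the formal neighbourhood of $U_0$ in $\Spec A$.

This formal neighbourhood is that of the zero section of $\Eb$, and its ring of functions is $\prod C_i=A$. We thus obtain an $A$-algebra homomorphism $A'\to A$. This is impossible for a domain of degree $p'>1$ over $A$.
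\end{proof}

\begin{rem}
Suppose that $q\equiv1\pmod\ell$, that $\tf=\{(1,n/d)\}$, and that $\rbar$ is unramified with scalar Frobenius. The line bundle $\Lc(m)\otimes\Lc(m')^{-1}$ on $W^\reg$ is $\GL_n$-equivariant, and the centre acts on it with weight $m-m'$. If its class in $\Cl(A)$ is zero, then it is trivial on $U_0$. The fibre of its module of sections at the scalar point is then a character of $\GL_n$, so $m\equiv m'\pmod n$.

Thus in this case distinct Hasse invariants with the same denominator give nonisomorphic modules over the same ring. In particular, if $d>2$ then $M_\infty$ is not self-dual.
\end{rem}

\end{document}
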